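\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\T}{{\sf T}}

\title{On a sharp Gaussian comparison inequality and its application
to sparse eigenvalues and restricted isometry constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limits of the largest and smallest $s$-sparse eigenvalues of a Gaussian sample covariance matrix when the sample size, the dimension and the sparsity grow proportionally. Equivalently, we find the exact restricted isometry constants of a Gaussian matrix, for which only bounds had been proved. The limits are variational formulas of Parisi type. They come from a family of Gaussian comparison inequalities, indexed by monotone step functions, whose first member is Gordon's inequality. The family is valid for every subset of the sphere, and it is asymptotically sharp for every sequence of sets closed under concatenation. We show that no single step function is optimal for sparse vectors. We also obtain the ground state energy of the Gaussian Hopfield model with either sign.
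\end{abstract}

\section{Introduction}\label{sec:intro}

Extreme eigenvalues over sparse directions occur throughout high-dimensional statistics. They are the null values of sparse principal components, they calibrate sparse versions of Roy's largest root test, and they decide whether a sensing matrix has the restricted isometry property.

Let $\widehat\Sigma$ be the sample covariance matrix of $n$ centered observations in $\R^d$ with covariance $\Sigma$, and let $\V(s,d)$ be the set of unit vectors with at most $s$ nonzero entries. Han, Xu and Zhou (2018) studied the statistic
\begin{equation}\label{eq:Q}
\widehat Q_{\max}=\sup_{v\in\V(s,d)}\bigg|\frac{\sqrt n\,v^\T(\widehat\Sigma-\Sigma)v}{v^\T\Sigma v}\bigg|.
\end{equation}
They approximated its law by that of a Gaussian maximum when $s$ is, up to logarithms, smaller than $n^{1/9}$. For Gaussian data with diagonal $\Sigma$, the ratio $\widehat Q_{\max}/\sqrt n$ is the restricted isometry constant $\delta_s$ of an $n\times d$ matrix with independent $N(0,1/n)$ entries (Cand\`es and Tao, 2005).

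The size of this statistic is known at the two ends of the range of $s$. For $s=d$ it follows from Bai and Yin (1993). For fixed or slowly growing $s$, laws of large numbers were proved by Cai, Jiang and Li (2021) and Dong, Jiang, Pham and Yao (2026). Limit laws for fixed $s$ were obtained by Feng, Tian, Wei and Yao (2022) for the Gaussian orthogonal ensemble, and by Jiang and Qi (2024) for $s=2$.

The central regime of compressed sensing is the proportional one, $d/n\to y$ and $s/d\to\rho$. Here upper bounds on $\delta_s$ were given by Cand\`es and Tao (2005) and improved by Blanchard, Cartis and Tanner (2011), Bah and Tanner (2010) and Stojnic (2013). Li, Xu and Gu (2019) gave lower bounds. Sakata and Kabashima (2015) studied the problem with the non-rigorous replica method. To our knowledge, it was not known even that $\delta_s$ converges.

This paper identifies the limit. For all $y\in(0,\infty)$ and $\rho\in(0,1]$ we prove that, almost surely,
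\[
\delta_s\ \to\ \Big[\inf_\gamma\big\{\cC_+(\gamma)+\sqrt y\,w_\rho(\gamma/\sqrt y)\big\}\Big]^2-1 .
\]
The infimum is over nonnegative nondecreasing step functions on $[0,1)$. The functional $\cC_+$ is elementary, and $w_\rho$ is computed from one-dimensional Gaussian integrals. A companion formula gives the smallest sparse eigenvalue.

The proof uses the theory of mean-field spin glasses. Its two halves are modeled on the interpolation of Guerra (2003) and on the cavity scheme of Aizenman, Sims and Starr (2003), as carried out by Panchenko (2014). The formulas are analogues of the zero-temperature Parisi formula of Auffinger and Chen (2017). The obstacle is that $\|Xv\|=\max_{\|u\|=1}u^\T Xv$ defines a bipartite model, which lacks the convexity behind Guerra's bound. For such models Mourrat (2021) proved a one-sided bound, and Chen and Mourrat (2025) showed that the cavity method produces a stationary point. Chen, Issa and Mourrat (2025) closed the gap for centered Ising spins by a convexity argument, and we borrow that general plan. Their theorem covers neither sparse vectors nor the smallest eigenvalue, which is a min-max problem. We remove constraints one at a time, as Franz and Leone (2003) did for diluted models, and we use cavity arguments in the rows, as in the work of Talagrand (2011) on the perceptron. What makes the two halves meet is a deterministic inequality, Lemma~\ref{lem:key}, which serves both ends of the spectrum.

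Two features of the result deserve mention. First, it is not specific to sparsity: the same formulas hold for any sequence of sets closed under concatenation. Secondly, when $\rho<1$ no step function attains the infimum. In particular, the bounds of Stojnic (2013), which correspond to constant $\gamma$, are not tight.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and the spectral norm, $\mathbb S^{d-1}$ for the unit sphere, and $a_+=\max(a,0)$. The support function of a compact set $\A$ is $h_\A(x)=\max_{v\in\A}v^\T x$. The letter $Z$ denotes a standard Gaussian vector of the appropriate dimension. For a random probability measure on unit vectors, $\langle\cdot\rangle$ is the average over independent samples $v^1,v^2,\dots$, and $R_{ll'}=(v^l)^\T v^{l'}$ is their overlap array. A formula containing $\pm$ stands for two formulas, one for each sign.

\subsection{Structure of the paper}

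Section~\ref{sec:main} states the comparison inequality and its sharpness. Section~\ref{sec:app1} treats sparse eigenvalues and restricted isometry constants, and Section~\ref{sec:app2} treats the Hopfield model. Section~\ref{sec:disc} lists what remains open. All proofs are in Section~\ref{sec:proof}.

\section{Main results}\label{sec:main}

For an $n\times d$ matrix $X$ and a nonempty compact set $\A\subset\mathbb S^{d-1}$, put
\[
\sigma_+(\A)=\max_{v\in\A}\frac{\|Xv\|}{\sqrt n},\qquad \sigma_-(\A)=\min_{v\in\A}\frac{\|Xv\|}{\sqrt n}.
\]

A \emph{profile} on $[0,T)$ is a function $\gamma$ that equals $\gamma_l$ on $[t_{l-1},t_l)$, where $0=t_0<\dots<t_k=T$ and $0\le\gamma_1\le\dots\le\gamma_k$. Given $F:\R^d\to\R$, set $F_k=F$ and
\begin{equation}\label{eq:rec}
F_{l-1}(x)=\frac1{\gamma_l}\log\E\exp\big\{\gamma_lF_l\big(x+\sqrt{t_l-t_{l-1}}\,Z\big)\big\},\qquad \cT_\gamma F=F_0(0).
\end{equation}
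When $\gamma_l=0$, the step is the plain expectation. Let $\cG$ be the set of profiles on $[0,1)$. For $\gamma\in\cG$ we define the \emph{$\gamma$-width}
\[
w(\gamma,\A)=d^{-1}\,\cT_\gamma\big(\sqrt d\,h_\A\big).
\]
Thus $w(0,\A)$ is the Gaussian width of $\A$ divided by $\sqrt d$. With $\Gamma(t)=\int_t^1\gamma$, we also define
\begin{equation}\label{eq:C}
\cC_\pm(\gamma,c)=\frac12\bigg\{c+\int_0^1\frac{dt}{c\pm\Gamma(t)}\bigg\},\qquad \cC_\pm(\gamma)=\min_c\cC_\pm(\gamma,c).
\end{equation}
Here $c$ ranges over the numbers with $c\pm\Gamma>0$ on $[0,1]$. The minimum is attained at the unique $c$ with $\int_0^1(c\pm\Gamma)^{-2}dt=1$. These functionals have the form found by Crisanti and Sommers (1992) for spherical models.

\begin{assumption}\label{a:gauss}
The entries of $X$ are independent $N(0,1)$ variables, and $d=d(n)$ satisfies $d/n\to y\in(0,\infty)$.
\end{assumption}

\begin{theorem}[Gaussian comparison inequality]\label{thm:bound}
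Under Assumption~\ref{a:gauss}, for any nonempty compact sets $\A_d\subset\mathbb S^{d-1}$ and any $\gamma\in\cG$,
\begin{align*}
\E\,\sigma_+(\A_d)&\le \cC_+(\gamma)+\sqrt y\,w(\gamma/\sqrt y,\A_d)+o(1),\\
\E\,\sigma_-(\A_d)&\ge \cC_-(\gamma)-\sqrt y\,w(\gamma/\sqrt y,\A_d)-o(1).
\end{align*}
\end{theorem}

Since $\cC_\pm(0)=1$, the case $\gamma=0$ is the asymptotic form of the inequality of Gordon (1985). The next theorem shows that the whole family leaves no gap, provided that members of the sets can be joined end to end.

\begin{assumption}\label{a:cat}
The nonempty compact sets $\A_d\subset\mathbb S^{d-1}$ are defined for all large multiples $d$ of a fixed positive integer. Whenever $v\in\A_d$ and $v'\in\A_{d'}$,
\[
(d+d')^{-1/2}\big(\sqrt d\,v,\sqrt{d'}\,v'\big)\in\A_{d+d'} .
\]
\end{assumption}

\begin{theorem}[Sharpness]\label{thm:sharp}
Under Assumptions~\ref{a:gauss} and \ref{a:cat}, the limit $w(\gamma)=\lim_dw(\gamma,\A_d)$ exists for every $\gamma\in\cG$. Almost surely and in mean,
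\begin{align}
\sigma_+(\A_d)&\to\cP_+:=\inf_{\gamma\in\cG}\big\{\cC_+(\gamma)+\sqrt y\,w(\gamma/\sqrt y)\big\},\label{eq:Pplus}\\
\sigma_-(\A_d)&\to\cP_-:=\Big[\sup_{\gamma\in\cG}\big\{\cC_-(\gamma)-\sqrt y\,w(\gamma/\sqrt y)\big\}\Big]_+ .\label{eq:Pminus}
\end{align}
Moreover, $\cP_++\cP_-\ge2$.
\end{theorem}

Three observations are in order. First, the sets need not be convex or symmetric, and their elements may have large coordinates. Secondly, the geometry enters only through the support function, evaluated at Gaussian vectors. Thirdly, \eqref{eq:Pplus} is a convex problem: $\cC_+(\gamma,c)$ is jointly convex, and $w$ is convex by \eqref{eq:control} below.

We now outline the proof. We split the rows of $X$ into blocks and replace the extremum by a free energy. After a small perturbation, the Gibbs measure is asymptotically a Ruelle cascade, which is described by the distribution function $\zeta$ of its overlap. The effect of one more block is then an explicit functional of $\zeta$. To prove Theorem~\ref{thm:bound}, we exchange the blocks one by one for a linear Gaussian field built from $\gamma$. The following lemma bounds the net effect of an exchange, whatever $\zeta$ is.

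\begin{lemma}\label{lem:key}
Let $\zeta,\gamma\in\cG$ be strictly positive, let $T>0$, and put $\eta(r)=\gamma(r/T)/\sqrt T$ for $0\le r<T$. Let $b$ be such that $D(t)=b-\int_t^1\zeta$ has the strict sign $\pm$ on $[0,1]$. Define $c$ by $\sqrt T\{c\pm\Gamma(0)\}|D(0)|=1$.
\begin{enumerate}
\item[(i)] If $c>0$, which is automatic for the minus sign, then
\[
\frac12\int_0^1\frac{dt}{D(t)}-\frac12\int_0^1\!\!\int_0^T\max\{\zeta(t),\eta(r)\}\,dr\,dt\ \le\ \pm\sqrt T\,\cC_\pm(\gamma,c)-\frac{bT}2 .
\]
\item[(ii)] If $\phi(t)=\int_0^tD^{-2}$ satisfies $\phi(1)=T$ and $\eta\circ\phi=\zeta$, then
\[
\frac12\int_0^1\frac{dt}{D(t)}-\frac12\int_0^1\zeta(t)\,d\{t\phi(t)\}\ =\ \pm\sqrt T\,\cC_\pm(\gamma)-\frac{bT}2 .
\]
\end{enumerate}
\end{lemma}

To prove Theorem~\ref{thm:sharp}, we add columns to the system. They feel a Gaussian field, and we show that its covariance is the function $\phi$ of the overlap. This is the equality case (ii), so the two bounds agree.

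\section{Application I: sparse eigenvalues and restricted isometry constants}\label{sec:app1}

For $\rho\in(0,1]$ and $\gamma\in\cG$, put
\begin{equation}\label{eq:wrho}
w_\rho(\gamma)=\min_{a>\Gamma(0),\ \lambda\ge0}\Big\{\cT_\gamma f_{a,\lambda}+\frac a2+\lambda\rho\Big\},\qquad f_{a,\lambda}(x)=\Big(\frac{x^2}{2a}-\lambda\Big)_+,\quad x\in\R .
\end{equation}
Let $\cP_\pm(y,\rho)$ be given by \eqref{eq:Pplus} and \eqref{eq:Pminus} with $w=w_\rho$.

\begin{theorem}\label{thm:rip}
Suppose that Assumption~\ref{a:gauss} holds and $s/d\to\rho\in(0,1]$. Let $\widehat\Sigma=X^\T X/n$. Almost surely,
\[
\max_{v\in\V(s,d)}v^\T\widehat\Sigma v\to\cP_+(y,\rho)^2,\qquad \min_{v\in\V(s,d)}v^\T\widehat\Sigma v\to\cP_-(y,\rho)^2,
\]
and
\[
\widehat Q_{\max}/\sqrt n=\delta_s\to\cP_+(y,\rho)^2-1 .
\]
\end{theorem}

Theorem~\ref{thm:rip} locates the phase transition of the restricted isometry property. The probability that $\delta_s\le\delta$ tends to one if $\cP_+(y,\rho)^2<1+\delta$, and to zero if $\cP_+(y,\rho)^2>1+\delta$. It also gives the first-order critical value of the sparse Roy test. When $\rho=1$, formula \eqref{eq:wrho} gives $w_1=\cC_-$, the profile $\gamma=0$ is optimal, and we recover the Bai--Yin limits $(1\pm\sqrt y)_+^2$. Every other value of $\rho$ behaves differently.

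\begin{theorem}\label{thm:strict}
Let $\rho<1$. For every $\gamma\in\cG$,
\[
\cP_+(y,\rho)<\cC_+(\gamma)+\sqrt y\,w_\rho(\gamma/\sqrt y),\qquad \cP_-(y,\rho)>\cC_-(\gamma)-\sqrt y\,w_\rho(\gamma/\sqrt y).
\]
\end{theorem}

\begin{remark}
Optimizing over constant profiles gives the bounds of Stojnic (2013). By Lemma~\ref{lem:transform}, $\sqrt y\,w_\rho(\gamma/\sqrt y)\ge\gamma/2$ for constant $\gamma$. Also $\cC_+\ge0$, and the choice $c=\gamma+1/\gamma$ gives $\cC_-(\gamma)\le\gamma/2+o(1)$ as $\gamma\to\infty$. So the best constant exists for the upper bound, and it exists for the lower bound whenever that bound is positive. Theorem~\ref{thm:strict} shows that both bounds are then strict.
\end{remark}

\begin{remark}
Theorem~\ref{thm:sharp} also covers correlated Gaussian data. Let $\Sigma$ be block diagonal with identical positive definite blocks of a fixed size. The sets $\{\Sigma^{1/2}v/\|\Sigma^{1/2}v\|:v\in\V(\lfloor\rho d\rfloor,d)\}$ satisfy Assumption~\ref{a:cat}. Hence $\widehat Q_{\max}/\sqrt n\to\cP_+^2-1$, where $w$ is the limiting width of these sets.
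\end{remark}

\section{Application II: ground states of the Hopfield model}\label{sec:app2}

The model of Hopfield (1982) with $n$ Gaussian patterns assigns to $u\in\{-1,1\}^d$ an energy proportional to $-\|Xu\|^2$. The opposite sign gives the problem of balancing $d$ Gaussian vectors in the Euclidean norm. Stojnic (2023) derived and evaluated nested expressions for both ground states, under stationarity conditions on an interpolation. The following statement needs no such condition.

\begin{theorem}\label{thm:hopfield}
Under Assumption~\ref{a:gauss}, almost surely,
\[
\frac1{nd}\max_{u\in\{-1,1\}^d}\|Xu\|^2\to\cP_+^2,\qquad \frac1{nd}\min_{u\in\{-1,1\}^d}\|Xu\|^2\to\cP_-^2 ,
\]
where $\cP_\pm$ are given by \eqref{eq:Pplus} and \eqref{eq:Pminus} with $w(\gamma)=\cT_\gamma f$ and $f(x)=|x|$ on $\R$.
\end{theorem}

Indeed, the sets $\A_d=d^{-1/2}\{-1,1\}^d$ satisfy Assumption~\ref{a:cat}, and $\sqrt d\,h_{\A_d}(x)=\sum_j|x_j|$. Since $\cT_\gamma$ is additive over coordinates, Theorem~\ref{thm:sharp} gives the result.

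\section{Discussion}\label{sec:disc}

Our results are of first order. They say nothing about the limit law of $\widehat Q_{\max}$ when $\rho\in(0,1)$, beyond the Gaussian concentration of $\sigma_\pm$ at scale $n^{-1/2}$. We have also not studied the optimal profile in the closure of $\cG$, or the two-sample statistic of Han, Xu and Zhou (2018).

The Gaussian assumption cannot simply be dropped from Theorem~\ref{thm:rip}. Take $y=1$, and let the entries equal $\pm(2/\rho)^{1/2}$ with probability $\rho/4$ each and $0$ otherwise. The normalized first row $v$ is $s$-sparse with high probability, and $v^\T\widehat\Sigma v\to2$. In contrast, $\cP_+(1,\rho)\le1+w_\rho(0)$, which tends to $1$ as $\rho\to0$. It would be interesting to know which entry distributions share the Gaussian limit.

\section{Proofs}\label{sec:proof}

Throughout this section we fix a sign, a number $\beta\ge2$ and an integer $m\ge2$. For $x\in\R^m$, put
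\[
U(x)=\beta\sqrt{m(1+\|x\|^2)}\quad\text{for the plus sign},\qquad U(x)=-\beta\|x\|^2/2\quad\text{for the minus sign}.
\]
In both cases $U$ has bounded second and third derivatives, and
\begin{equation}\label{eq:growth}
-C(1+\|x\|^2)\le U(x)\le C(1+\|x\|).
\end{equation}
Constants $C$ never depend on $n$, $d$ or $N$. When $n=mB$, we split $X$ into blocks $X_1,\dots,X_B$ of $m$ rows and set $H(v)=\sum_{i\le B}U(X_iv)$.

A \emph{cascade law} on $[0,T]$ is a distribution function whose support is a finite set $0=t_0<\dots<t_k=T$. We also regard it as a profile on $[0,T)$. The \emph{tilted chain} $P_F$ attached to \eqref{eq:rec} starts at $x_0=0$, and its $l$th step has density $\exp[\gamma_l\{F_l(x_l)-F_{l-1}(x_{l-1})\}]$ with respect to $N(x_{l-1},(t_l-t_{l-1})I)$. For $0\le l\le k$, let $P_F^l$ be the law of the endpoints $(x,x')$ of two copies of the chain that share their first $l$ steps and then move independently. The standard facts that we use are collected in Section~\ref{sec:aux}.

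\subsection{Proof of the main results}

We need two lemmas about $U$. The first relates $H$ to $\sigma_\pm$.

\begin{lemma}\label{lem:reduce}
Let $n=mB$ and let $\F\subset\mathbb S^{d-1}$ be finite. For the minus sign, $\max_\F H=-\beta n\,\sigma_-(\F)^2/2$. For the plus sign,
\[
\sqrt{1-1/m}\ \E\,\sigma_+(\F)\le(\beta n)^{-1}\E\max_\F H\le\E\,\sigma_+(\F)+m^{-1/2}.
\]
\end{lemma}

The second describes one block. Let $\zeta$ be a cascade law on $[0,1]$. For $b<0$ or $b>\int_0^1\zeta$, put
\[
D(t)=b-\int_t^1\zeta,\qquad \phi(t)=\int_0^tD^{-2},\qquad V(b)=\frac12\int_0^1\frac{dt}{D(t)} .
\]
Let $\kappa(b)=\beta^2b/2$ for the plus sign, and $\kappa(b)=0$ for the minus sign.

\begin{lemma}\label{lem:block}
\begin{enumerate}
\item[(i)] For the minus sign, $\cT_\zeta U=mV(-1/\beta)$. For the plus sign, $\cT_\zeta U\le m\{V(b)+\kappa(b)\}+1/(2b)$ for every $b>\int_0^1\zeta$.
\item[(ii)] For the minus sign let $b=-1/\beta$. For the plus sign let $b>\int_0^1\zeta$ be the unique solution of $\phi(1)=\beta^2$. Then $\phi(1)\le\beta^2$, and $\phi$ has a Lipschitz constant depending only on $\beta$. There are numbers $\epsilon_m\to0$, depending only on $\beta$ and $m$, such that
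\[
m^{-1}\cT_\zeta U\ge V(b)+\kappa(b)-\epsilon_m,\qquad \max_{0\le l\le k}\big|m^{-1}\E_{P_U^l}\nabla U(x)^\T\nabla U(x')-\phi(t_l)\big|\le\epsilon_m .
\]
\end{enumerate}
\end{lemma}

\subsubsection{Proof of Theorem~\ref{thm:bound}}

\textbf{Step I: reductions.} Increasing $\gamma$ decreases $\cC_+$ and increases $\cC_-$, and $w$ is Lipschitz in $\gamma$. So we may assume $0<\gamma_1<\dots<\gamma_k$. Passing to a subsequence, we may assume $w(\gamma/\sqrt y,\A_d)\to w_*$. Since $\|Xv\|$ increases when rows are added, we may add or delete fewer than $m$ rows and assume $n=mB$.

For the plus sign let $\tau=1$. For the minus sign let $\tau=\cC_-(\gamma)-\sqrt y\,w_*$, which we may assume to be positive. Take $\beta>\gamma_k/\tau$, and put $T=\beta^2\tau^2$ and $\eta(r)=\gamma(r/T)/\sqrt T$. Then $\eta$ is a cascade law on $[0,T]$. Let $\F\subset\A_d$ be a $\beta^{-1}$-net of $\A_d$ with $|\F|\le(3\beta)^d$.

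\medskip
\textbf{Step II: interpolation.} Let $\nu_\alpha$ and $z(\alpha)\in\R^d$ be the weights and the field of the cascade with law $\eta$, as in Lemma~\ref{lem:cascade}. Let $\xi$ be the perturbation of Lemma~\ref{lem:GG}, with $N=n$ and parameter $\theta$. Let $X_1,X_2,\dots$ be independent Gaussian $m\times d$ blocks. Define
\[
\varphi(j,t)=\frac1n\E\log\sum_\alpha\sum_{v\in\F}\nu_\alpha\exp\Big\{\sum_{i\le j}U(X_iv)+\sqrt{n(1-t)}\,v^\T z(\alpha)+\xi(v)\Big\},
\]
and let $\langle\cdot\rangle$ be the corresponding Gibbs average. Put $\bar\varphi(t)=\E\varphi(\pi_t,t)$, where $\pi_t$ is Poisson with mean $Bt$. Gaussian integration by parts gives $\bar\varphi'(t)=\E\Delta(\pi_t,t)$, with
\begin{equation}\label{eq:Delta}
\Delta(j,t)=\frac1m\E\log\big\langle e^{U(X_{j+1}v)}\big\rangle-\frac12\E\langle T-R_{12}Y_{12}\rangle .
\end{equation}
Here $Y_{12}\in[0,T]$ is the overlap of the leaves $\alpha^1$ and $\alpha^2$.

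By Jensen's inequality, $\E\log\langle e^{U(X_{j+1}v)}\rangle$ lies between $\E U(Z)$ and $\log\E e^{U(Z)}$. Hence $\Delta$ is uniformly bounded, and $\bar\varphi(1)=\varphi(B,1)+O(n^{-1/2})$. The perturbation increases $\varphi$ by an amount between $0$ and $O(n^{-1/4})$. Lemmas~\ref{lem:cascade}(i) and \ref{lem:transform} now give, uniformly in $\theta$,
\begin{equation}\label{eq:ends}
\bar\varphi(1)\ge n^{-1}\E\max_\F H-o(1),\qquad \bar\varphi(0)\le y\log(3\beta)+\beta\tau\sqrt y\,w_*+o(1).
\end{equation}

For $j\le2B$, the log-partition function has variance $O(n)$. Indeed, given the blocks and $\xi$, Lemma~\ref{lem:cascade}(i) writes it as $\cT_\eta F$ plus a term bounded in $L^2$. The gradient of $\cT_\eta F$ in the remaining Gaussian variables is an average of gradients of the Hamiltonian. Its squared norm is thus at most $C(n+\|X\|^2)$, where $X$ stacks the first $j$ blocks. The Gaussian Poincar\'e inequality gives the claim. So Lemma~\ref{lem:GG} applies to the $v$-marginal of the Gibbs measure.

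\medskip
\textbf{Step III: the derivative.} We claim that, uniformly in $j\le2B$ and $t\in[0,1]$,
\begin{equation}\label{eq:claim}
\E_\theta\Delta(j,t)\le\Lambda+o(1),\qquad
\Lambda=\begin{cases}\beta\,\cC_+(\gamma)+C_\gamma\beta/m&\text{for the plus sign},\\ -\beta\tau\,\cC_-(\gamma)+\beta\tau^2/2&\text{for the minus sign},\end{cases}
\end{equation}
where $C_\gamma$ depends only on $\gamma$. Take any sequence $(j_n,t_n)$. By Lemma~\ref{lem:GG}(i), it suffices to bound $\limsup\Delta$ along parameters $\theta_n$ for which the Ghirlanda--Guerra identities hold asymptotically. Along a subsequence, the array $(R_{ll'})$ then has the same limit as the arrays of cascades with laws $\zeta_p$, $p\to\infty$. By Lemmas~\ref{lem:sample} and \ref{lem:cascade}(i), the first term of \eqref{eq:Delta} tends to $\lim_pm^{-1}\cT_{\zeta_p}U$.

By Lemma~\ref{lem:cascade}(ii), $Y_{12}$ has distribution function $\eta$. If $\zeta^{(n)}$ is the distribution function of $R_{12}$, then
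\[
\E\langle R_{12}Y_{12}\rangle\le\int_0^1\!\!\int_0^T\E\langle1\{R_{12}>t',\,Y_{12}>r\}\rangle\,dr\,dt'\le T-\int_0^1\!\!\int_0^T\max\{\zeta^{(n)}(t'),\eta(r)\}\,dr\,dt'.
\]
It therefore suffices to show that, for every cascade law $\zeta$ on $[0,1]$,
\[
m^{-1}\cT_\zeta U-\frac12\int_0^1\!\!\int_0^T\max\{\zeta(t),\eta(r)\}\,dr\,dt\le\Lambda .
\]
For the minus sign, apply Lemmas~\ref{lem:block}(i) and \ref{lem:key}(i) with $b=-1/\beta$, and use $\cC_-(\gamma,c)\ge\cC_-(\gamma)$. For the plus sign, let $c$ be the minimizer in \eqref{eq:C}, and apply the same lemmas with
\[
b=\int_0^1\zeta+\frac1{\beta\{c+\Gamma(0)\}} .
\]
Then $\kappa(b)$ cancels $bT/2$, and $1/b\le\beta\{c+\Gamma(0)\}$. This proves \eqref{eq:claim}.

Since $\Pr(\pi_t>2B)\to0$ uniformly in $t$, \eqref{eq:ends} and \eqref{eq:claim} yield
\[
(\beta n)^{-1}\E\max_\F H\le\beta^{-1}y\log(3\beta)+\tau\sqrt y\,w_*+\Lambda/\beta+o(1).
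\]
The sum $\tau\sqrt y\,w_*+\Lambda/\beta$ equals $\cC_+(\gamma)+\sqrt y\,w_*+C_\gamma/m$ for the plus sign, and $-\tau^2/2$ for the minus sign. We also have $|\sigma_\pm(\F)-\sigma_\pm(\A_d)|\le\|X\|/(\beta\sqrt n)$ and $\mathrm{Var}\,\sigma_\pm\le1/n$. Apply Lemma~\ref{lem:reduce}, and let $\beta$ and $m$ tend to infinity. \qed

\subsubsection{Proof of Theorem~\ref{thm:sharp}}

Assumption~\ref{a:cat} and Lemma~\ref{lem:transform}(i) show that $d\,w(\gamma,\A_d)$ is superadditive in $d$. So $w(\gamma)$ exists by Fekete's lemma. Profiles bounded by a given constant form a totally bounded subset of $L^1$. By Lemma~\ref{lem:transform}(ii), the convergence is uniform on such a set.

For admissible $c$ and $c'$, convexity of $x\mapsto1/x$ gives $\cC_+(\gamma,c)+\cC_-(\gamma,c')\ge\bar c+1/\bar c\ge2$, where $\bar c=(c+c')/2$. Hence $\cP_++\cP_-\ge2$.

The functions $\sigma_\pm$ are $n^{-1/2}$-Lipschitz in $X$. By Gaussian concentration, it suffices to prove convergence of their means. In view of Theorem~\ref{thm:bound}, it remains to show
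\begin{equation}\label{eq:goal}
\liminf\E\,\sigma_+(\A_d)\ge\cP_+,\qquad\limsup\E\,\sigma_-(\A_d)\le\cP_- .
\end{equation}

\textbf{Step I: product sets.} Fix an admissible dimension $M$ and a positive integer $\ell$. Put $n_1=\ell m$ and $y'=M/n_1$. Let $\F\subset\A_M$ be a $\beta^{-2}$-net with $|\F|\le(3\beta^2)^M$. Then $\F_N=N^{-1/2}\F^N$ is contained in $\A_{NM}$. Consider the system with $B=N\ell$ blocks and partition function
\[
Z_N=\sum_{v\in\F_N}\exp\{H(v)+\xi(v)\},
\]
where $\xi$ is the perturbation of Lemma~\ref{lem:GG}. Let $a_N(\theta)=\E\log Z_{N+1}-\E\log Z_N$. Averaging the increments gives
\begin{equation}\label{eq:ASS}
\liminf_N\frac1{Nn_1}\E\max_{\F_N}H\ge\frac1{n_1}\liminf_N\E_\theta a_N-y'\log(3\beta^2).
\end{equation}

\textbf{Step II: the increment.} Put $\varepsilon=1/(N+1)$ and $g_i(v)=\sqrt{1-\varepsilon}\,X_iv$. The elements of $\F_{N+1}$ are the vectors $(\sqrt{1-\varepsilon}\,v,\sqrt\varepsilon\,u)$ with $v\in\F_N$ and $u\in\F$. In the system of size $N+1$, the $i$th block acts as $g_i(v)+\sqrt\varepsilon\,Y_iu$. In the system of size $N$, it has the same law as $g_i(v)+\sqrt\varepsilon\,X_i'v$. Here $Y_i$ and $X_i'$ are independent Gaussian matrices. The covariances of the two perturbations differ by $O(N^{-1/4})$. So by \eqref{eq:interp} we may use $\xi(v)$ in both systems, at a cost $o(1)$.

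Let $G_N$ be the probability measure on $\F_N$ proportional to
\[
\exp\Big\{\sum_{i\le B}\Big(U+\frac\varepsilon2\operatorname{tr}\nabla^2U\Big)(g_i(v))+\xi(v)\Big\},
\]
and let $\langle\cdot\rangle$ be its average. For independent standard Gaussian vectors $g_i'\in\R^m$, Taylor's formula gives
\[
\sum_{i\le B}U(g_i+\sqrt\varepsilon g_i')=\sum_{i\le B}\Big(U+\frac\varepsilon2\operatorname{tr}\nabla^2U\Big)(g_i)+\sqrt\varepsilon\sum_{i\le B}\nabla U(g_i)^\T g_i'+\mathcal E ,
\]
where, for any fixed $(g_i)$,
\[
\E|\mathcal E|\le CN^{-1/2},\qquad|\mathcal E|\le C\varepsilon\sum_{i\le B}(1+\|g_i'\|^2).
\]
We apply this with $g_i'=Y_iu$ and with $g_i'=X_i'v$. Define
\[
Q(v,v')=\frac1B\sum_{i\le B}Q_i(v,v'),\qquad Q_i(v,v')=\frac1m\nabla U(g_i(v))^\T\nabla U(g_i(v')).
\]
On the event $\|X\|\le C\sqrt N$, the kernel $Q$ is bounded. The complementary event has exponentially small probability and contributes $o(1)$, since all the logarithms are bounded in $L^2$ by a power of $N$.

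Now apply Lemma~\ref{lem:sample}(i), conditionally on $X$ and $\xi$. With finitely many samples in place of $G_N$, any term that is $o(1)$ in $L^1$ for each fixed $(v,u)$ can be dropped. This applies to $\mathcal E$, and to the effect of $u$ on the $\ell$ new blocks. We obtain, uniformly in $\theta$,
\begin{equation}\label{eq:incr}
a_N=\E\log\Big\langle\sum_{u\in\F}\exp\Big\{\sqrt{n_1}\,u^\T z(v)+\sum_{i\le\ell}U(\tilde g_i(v))\Big\}\Big\rangle-\E\log\big\langle e^{\sqrt{n_1}\,z'(v)}\big\rangle+o(1).
\end{equation}
Given $X$ and $\xi$, the fields $z\in\R^M$, $\tilde g_i\in\R^m$ and $z'\in\R$ are centered, Gaussian and independent, with independent coordinates. Their coordinate covariances are $Q(v,v')$, $v^\T v'$ and $Q(v,v')\,v^\T v'$, respectively. By Jensen's inequality, $a_N$ is uniformly bounded.

\medskip
\textbf{Step III: the covariance $Q$.} Let $G_N^{(p)}$ be $G_N$ with its first $p$ blocks removed. Each of these models satisfies the variance condition of Lemma~\ref{lem:GG}, by the Poincar\'e inequality. So we can choose $\theta_N$ such that $a_N(\theta_N)\le\E_\theta a_N+o(1)$ and the Ghirlanda--Guerra identities hold asymptotically for every $G_N^{(p)}$, $p\ge0$. Pass to a subsequence along which $a_N(\theta_N)$ tends to its lower limit and all the overlap arrays converge in law.

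The measure $G_N$ is a tilt of $G_N^{(p)}$ by $p$ independent blocks. By Lemmas~\ref{lem:sample}(ii) and \ref{lem:cascade}(ii), such a tilt does not change the limiting law of $R_{12}$. So this law, call it $\zeta$, is the same for all $p$. Choose cascade laws $\zeta_j\to\zeta$ on $[0,1]$, and let $b_j$ and $\phi_j$ be given by Lemma~\ref{lem:block}(ii). Along a subsequence, $\phi_j$ converges uniformly to a Lipschitz function $\phi$. We set $\phi=0$ on $[-1,0]$.

Let $p$ be even. The blocks are exchangeable, and all moments of $Q_i(v^1,v^2)$ are bounded by Lemma~\ref{lem:sample}(ii). Therefore
\[
\E\big\langle\{Q(v^1,v^2)-\phi(R_{12})\}^p\big\rangle=\E\Big\langle\prod_{i\le p}\{Q_i(v^1,v^2)-\phi(R_{12})\}\Big\rangle+o(1).
\]
We apply Lemma~\ref{lem:sample}(ii) to $G_N^{(p)}$. The limit of the right side is the limit, as $j\to\infty$, of the same expression for the cascade with law $\zeta_j$, tilted by $p$ blocks. In that cascade, given $R_{12}=t_l$, the $p$ pairs of fields are independent with law $P_U^l$, by Lemma~\ref{lem:cascade}(ii). So Lemma~\ref{lem:block}(ii) bounds the limit by $\epsilon_m^p$. The same argument with one sample bounds the limit of $\E\langle\{Q(v^1,v^1)-\phi(1)\}^p\rangle$ by $\epsilon_m^p$.

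Since $p$ is arbitrary, every limit in law of the joint array $(R_{ll'},Q(v^l,v^{l'}))$ satisfies
\begin{equation}\label{eq:Qphi}
|Q_{ll'}-\phi(R_{ll'})|\le\epsilon_m\quad\text{almost surely, for all }l,l'.
\end{equation}

\textbf{Step IV: evaluation.} In \eqref{eq:incr}, replace $G_N$ by the empirical measure of $K$ samples. By Lemma~\ref{lem:sample}(i), the error tends to zero as $K\to\infty$, uniformly in $N$. For fixed $K$, the result is the expectation of a continuous function of the two $K\times K$ arrays, so we may let $N\to\infty$ along a further subsequence. In the limit, $(\phi(R_{ll'}))$ is a covariance matrix, because it is a limit of cascade covariances. By \eqref{eq:Qphi} and \eqref{eq:interp}, replacing $Q$ by $\phi(R)$ costs at most $2n_1\epsilon_m$. What remains is the limit, as $j\to\infty$, of the $K$-sample expression for the cascade with law $\zeta_j$ and with $Q=\phi_j(R)$. Now let $K\to\infty$.

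Write $T_j=\phi_j(1)$. Define $\eta_j$ by $\eta_j\circ\phi_j=\zeta_j$, and let $\gamma^{(j)}(t)=\sqrt{T_j}\,\eta_j(T_jt)$. Then $\gamma^{(j)}\in\cG$ and $\gamma^{(j)}\le\beta$. We evaluate the cascade expression by Lemma~\ref{lem:cascade}(i) and the additivity of the recursion, bounding the sum over $u$ below by its largest term. This gives
\[
\lim_Na_N\ge\liminf_j\Big[\cT_{\eta_j}(\sqrt{n_1}\,h_\F)+\ell\,\cT_{\zeta_j}U-\frac{n_1}2\int_0^1\zeta_j\,d\{t\phi_j(t)\}\Big]-2n_1\epsilon_m .
\]
By Lemmas~\ref{lem:transform}(iii), \ref{lem:block}(ii) and \ref{lem:key}(ii), the bracket divided by $n_1$ is at least
\begin{equation}\label{eq:final}
\sqrt{T_j}\,\Big\{\sqrt{y'}\,w\big(\gamma^{(j)}/\sqrt{y'},\F\big)\pm\cC_\pm(\gamma^{(j)})\Big\}+\kappa(b_j)-\frac{b_jT_j}2-\epsilon_m .
\end{equation}

By Lemma~\ref{lem:transform}(ii), replacing $\F$ by $\A_M$ changes \eqref{eq:final} by at most $1+\sqrt{y'}$. Choose $m$ so large that $\epsilon_m\le1$ and $\beta\le\sqrt m$. Then choose $M$ so large, and $y'$ so close to $y$, that replacing $\sqrt{y'}\,w(\gamma/\sqrt{y'},\A_M)$ by $\sqrt y\,w(\gamma/\sqrt y)$ changes \eqref{eq:final} by at most $1$, uniformly over $\gamma\le\beta$. We take $y'>y$ for the plus sign and $y'<y$ for the minus sign.

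For the plus sign, $T_j=\beta^2$ and $\kappa(b_j)=b_jT_j/2$. So \eqref{eq:final} is at least $\beta\cP_+-C_y$, where $C_y$ depends only on $y$. For the minus sign, $b_j=-1/\beta$, and \eqref{eq:final} is at least
\[
-\sqrt{T_j}\,\cP_-+\frac{T_j}{2\beta}-C_y\ \ge\ -\frac\beta2\cP_-^2-C_y .
\]
By \eqref{eq:ASS} and Lemma~\ref{lem:reduce}, for the $Nn_1\times NM$ Gaussian matrix,
\[
\liminf_N\E\,\sigma_+(\F_N)\ge\cP_+-C_y\frac{\log\beta}\beta,\qquad\limsup_N\E\,\sigma_-(\F_N)^2\le\cP_-^2+C_y\frac{\log\beta}\beta .
\]

Finally, write $d=NM+r$ with $r$ admissible and bounded. By Assumption~\ref{a:cat}, each vector of $\F_N$, padded with zeros, is within $o(1)$ of $\A_d$. Moreover $Nn_1/n\to y/y'$. So eventually $Nn_1\le n$ for the plus sign, and $Nn_1\ge n$ for the minus sign. Since $\|Xv\|$ is monotone in the number of rows, the last display carries over to $\sigma_\pm(\A_d)$, up to a factor $\sqrt{y/y'}$. Letting $y'\to y$ and $\beta\to\infty$ proves \eqref{eq:goal}. \qed

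\subsubsection{Proof of Theorem~\ref{thm:rip}}

If $s\le s'$, every vector of $\V(s',d)$ is within $\sqrt{2(1-s/s')}$ of $\V(s,d)$. So we may take $s=\lfloor\rho d\rfloor$, and then Assumption~\ref{a:cat} holds. The inequality $\cP_++\cP_-\ge2$ implies $\cP_+^2-1\ge1-\cP_-^2$, so the statement on $\delta_s$ follows from the first two. It remains to show that $w=w_\rho$.

For $v\in\V(s,d)$ and $x\in\R^d$,
\[
\sqrt d\,v^\T x\le\sum_{j\le d}f_{a,\lambda}(x_j)+d\Big(\frac a2+\lambda\rho\Big).
\]
Monotonicity and additivity of $\cT_\gamma$ give $w\le w_\rho$.

The expression minimized in \eqref{eq:wrho} is at least $a/2+\lambda\rho$. By \eqref{eq:quad}, it is also at least $\frac12\int_0^1(a-\Gamma)^{-1}dt-\lambda$, which diverges as $a\downarrow\Gamma(0)$. So the minimum is attained. Let $(a,\lambda)$ be a minimizer, put $f=f_{a,\lambda}$, and let $x_*$ be the endpoint of the chain $P_f$. It has a positive density and Gaussian tails. The derivative in $\lambda$ is $\rho-\Pr(x_*^2>2a\lambda)$, so $\lambda>0$ if $\rho<1$, and $\lambda=0$ if $\rho=1$. In both cases the first-order conditions read
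\begin{equation}\label{eq:foc}
\Pr(x_*^2>2a\lambda)=\rho,\qquad\E\big[x_*^2\,1\{x_*^2>2a\lambda\}\big]=a^2 .
\end{equation}
In particular, $\E f(x_*)=a/2-\lambda\rho$.

Let $x$ consist of $d$ independent copies of $x_*$. Since $h_{\V(s,d)}(x)^2$ is the sum of the $s$ largest values $x_j^2$, the law of large numbers gives $h_{\V(s,d)}(x)/\sqrt d\to a$. Apply \eqref{eq:tangent} with $F=\sum_jf(x_j)$ and $F'=\sqrt d\,h_{\V(s,d)}$. By Fatou's lemma,
\[
w(\gamma)\ge\cT_\gamma f+a-\E f(x_*)=w_\rho(\gamma).\tag*{\qed}
\]

\subsubsection{Proof of Theorem~\ref{thm:strict}}

We perturb $\gamma$ near $t=1$, following an idea of Auffinger, Chen and Zeng (2020). Let $\gamma_\delta=\gamma+\delta\,1_{[1-\varepsilon,1)}$, with $\varepsilon$ smaller than the length of the last step of $\gamma$. At the minimizing $c$ in \eqref{eq:C} we have $\int_0^1(c\pm\Gamma)^{-2}dt=1$. Hence, at $\delta=0$,
\begin{equation}\label{eq:dC}
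\partial_\delta\,\cC_\pm(\gamma_\delta)=\mp\frac12\int_0^1\frac{\min(\varepsilon,1-t)}{\{c\pm\Gamma(t)\}^2}\,dt=\mp\frac\varepsilon2+O(\varepsilon^2).
\end{equation}

Let $\bar\gamma=\gamma/\sqrt y$, and let $f=f_{a,\lambda}$ be optimal for $w_\rho(\bar\gamma)$. By the Cole--Hopf transformation, $\cT_{\bar\gamma}f=\Phi(0,0)$, where
\[
\partial_t\Phi+\tfrac12(\Phi_{xx}+\bar\gamma\,\Phi_x^2)=0,\qquad\Phi(1,\cdot)=f .
\]
Let $W$ be a Brownian motion, and let $dx_t=\bar\gamma(t)\Phi_x(t,x_t)\,dt+dW_t$ with $x_0=0$. This diffusion interpolates the chain $P_f$, and $\Phi_x(t,x_t)=\E\{f'(x_1)\mid x_t\}$. By \eqref{eq:foc}, $\E f'(x_1)^2=1$. Differentiating the equation in $\delta$ and applying It\^o's formula, we get at $\delta=0$
\[
\partial_\delta\,\sqrt y\,\cT_{\gamma_\delta/\sqrt y}f=\frac12\int_{1-\varepsilon}^1\E\,\Phi_x(t,x_t)^2\,dt=\frac\varepsilon2-\frac12\int_{1-\varepsilon}^1\E\,\mathrm{Var}\{f'(x_1)\mid x_t\}\,dt .
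\]

Since $\rho<1$, the derivative $f'$ has a jump at $\bar x=\sqrt{2a\lambda}>0$. For $t$ near $1$, the density of $x_t$ is bounded below near $\bar x$. Given $x_t$, the law of $x_1$ is $N(x_t,1-t)$ tilted by $e^{\bar\gamma(t)f}$. When $|x_t-\bar x|\le\sqrt{1-t}$, this law gives mass bounded below to each of the two intervals of length $\sqrt{1-t}$ adjacent to $\bar x$. So the expected conditional variance is at least a constant times $\sqrt{1-t}$. The last display is therefore at most $\varepsilon/2-c_0\varepsilon^{3/2}$, for some $c_0>0$.

As $w_\rho$ is a minimum over $(a,\lambda)$, the same bound holds for the upper right derivative of $\sqrt y\,w_\rho(\gamma_\delta/\sqrt y)$. Comparing with \eqref{eq:dC}, we see that for small $\varepsilon$ and then small $\delta$, the profile $\gamma_\delta$ is strictly better than $\gamma$ in both problems. \qed

\subsection{Proofs of the supporting lemmas}

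\subsubsection{Proof of Lemma~\ref{lem:key}}

Put $J(r)=\pm\sqrt T\{c\pm\Gamma(r/T)\}$. Then $J'=-\eta$ and $J(0)D(0)=1$, and $J$ has the same strict sign as $D$. Also
\[
J(T)+\int_0^T\frac{dr}{J(r)}=\pm2\sqrt T\,\cC_\pm(\gamma,c).
\]

Build a monotone path $(t,r)$ from $(0,0)$ to $(1,T)$ by running through the steps of $\zeta$ and of $\eta$ in increasing order of their values. The path moves in $t$ for a step of $\zeta$, and in $r$ for a step of $\eta$. Let $\omega$ be the current value. Along the path, $\omega$ is positive and nondecreasing, $dD=\omega\,dt$ and $dJ=-\omega\,dr$. As the rectangle $[0,t]\times[0,r]$ grows, $\max(\zeta,\eta)$ equals $\omega$ on the added strip. Hence
\[
\int\omega\,d(tr)=\int_0^1\!\!\int_0^T\max\{\zeta(t),\eta(r)\}\,dr\,dt .
\]

The function $\Xi=DJ-1-\log(DJ)$ is nonnegative and vanishes at the start of the path. Since $1/\omega$ is positive and nonincreasing, summation by parts gives
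\[
0\le\int\frac{d\Xi}\omega=\int\Big(J-\frac1D\Big)dt-\int\Big(D-\frac1J\Big)dr .
\]
Integration by parts gives $\int J\,dt=J(T)+\int t\omega\,dr$ and $\int D\,dr=bT-\int r\omega\,dt$. Therefore
\begin{equation}\label{eq:keyineq}
\int_0^1\frac{dt}D-\int\omega\,d(tr)\le J(T)+\int_0^T\frac{dr}J-bT ,
\end{equation}
which is (i).

For (ii), use the path $r=\phi(t)$, with $\omega=\zeta(t)$. Then $d(1/D)=-\omega\,dr=dJ$, so $J=1/D$ along the path. In particular $J$ has the same strict sign as $D$, so $c$ is admissible, and $\Xi=0$. Thus \eqref{eq:keyineq} is an equality. Finally,
\[
\int_0^1\{c\pm\Gamma(t)\}^{-2}dt=\int_0^TJ^{-2}dr=\int_0^1D^2\,d\phi=1 ,
\]
so $c$ is the minimizer in \eqref{eq:C}. \qed

\subsubsection{Proof of Lemma~\ref{lem:reduce}}

The identity for the minus sign is immediate, and the upper bound for the plus sign is the Cauchy--Schwarz inequality. For the lower bound, choose a maximizer $v_*$ of $\|Xv\|$ over $\F$ as a function of $X^\T X$. By rotation invariance, $Xv_*/\|Xv_*\|$ is uniform on $\mathbb S^{n-1}$ and independent of $\|Xv_*\|$. The expected norm of $m$ of its coordinates is $\E\chi_m/\E\chi_n\ge\sqrt{(m-1)/n}$. Hence
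\[
\E H(v_*)\ge\beta B\sqrt m\,\sqrt{(m-1)/n}\ \E\|Xv_*\|=\beta n\sqrt{1-1/m}\ \E\,\sigma_+(\F).\tag*{\qed}
\]

\subsubsection{Proof of Lemma~\ref{lem:block}}

For $F(x)=\|x\|^2/(2b)$ on $\R^m$, completing the square in \eqref{eq:rec} gives
\begin{equation}\label{eq:quad}
F_l(x)=\frac{\|x\|^2}{2D(t_l)}+\frac m2\int_{t_l}^1\frac{dt}{D(t)} .
\end{equation}
Under $P_F$, the sequence $x_l/D(t_l)$ has independent centered Gaussian increments, with covariance $\{\phi(t_l)-\phi(t_{l-1})\}I$. So under $P_F^l$, the coordinates of $(x/b,x'/b)$ are independent Gaussian pairs, with variances $\phi(1)$ and covariance $\phi(t_l)$. For the minus sign, $U=F$ and $|D|\ge1/\beta$. This proves all the claims in that case, with $\epsilon_m=0$.

For the plus sign, let $\bar U(x)=(1+\|x\|^2)/(2b)+m\kappa(b)$. Then
\[
\bar U(x)-U(x)=\frac1{2b}\Big(\sqrt{1+\|x\|^2}-\beta b\sqrt m\Big)^2\ge0,
\]
and (i) follows from \eqref{eq:quad}.

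Since $D(t)\le D(0)+t$, we have $\phi(1)\ge1/[D(0)\{D(0)+1\}]$. So $\phi(1)$ decreases from $\infty$ to $0$ as $b$ increases from $\int_0^1\zeta$, and $\phi(1)=\beta^2$ has a unique solution. At this solution, $D(0)$ is bounded below in terms of $\beta$, which gives the Lipschitz bound. From $b-1\le D\le b$ we also get $1/\beta\le b\le1+1/\beta$.

The endpoint of $P_{\bar U}$ has law $N(0,\beta^2b^2I)$. Hence $\E_{P_{\bar U}}(\bar U-U)\le C_\beta$, with $C_\beta$ depending only on $\beta$. By \eqref{eq:tangent},
\[
0\le\cT_\zeta\bar U-\cT_\zeta U\le C_\beta ,
\]
which gives the first inequality in (ii).

Let $e_l=\bar U_l(x_l)-U_l(x_l)\ge0$, and let $\zeta_l<1$ be the value of $\zeta$ on $[t_{l-1},t_l)$. The relative entropy of the $l$th step of $P_U$ with respect to that of $P_{\bar U}$ has mean $\zeta_l\,\E_{P_U}(e_{l-1}-e_l)$, which is therefore nonnegative. So
\[
\mathrm{KL}(P_U\,\|\,P_{\bar U})\le\sum_l\E_{P_U}(e_{l-1}-e_l)\le e_0\le C_\beta .
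\]
By the chain rule, $\mathrm{KL}(P_U^l\,\|\,P_{\bar U}^l)\le2C_\beta$ for every $l$. The variable
\[
m^{-1}\nabla U(x)^\T\nabla U(x')=\frac{\beta^2\,x^\T x'}{\sqrt{(1+\|x\|^2)(1+\|x'\|^2)}}
\]
is bounded by $\beta^2$. By Chebyshev's inequality, its difference from $\phi(t_l)$ tends to zero in probability under $P_{\bar U}^l$ as $m\to\infty$, uniformly in $\zeta$ and $l$. The entropy inequality
\[
P(A)\le\frac{\mathrm{KL}(P\,\|\,P')+\log2}{\log\{1/P'(A)\}}
\]
transfers this convergence to $P_U^l$. This gives the second inequality in (ii). \qed

\subsection{Auxiliary lemmas}\label{sec:aux}

We have used the following form of Gaussian interpolation. If $g$ and $g'$ are centered Gaussian vectors whose covariances differ entrywise by at most $\delta$, then for any constants $c_i$,
\begin{equation}\label{eq:interp}
\Big|\E\log\sum_ie^{c_i+g_i}-\E\log\sum_ie^{c_i+g_i'}\Big|\le\delta .
\end{equation}

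\begin{lemma}\label{lem:transform}
\begin{enumerate}
\item[(i)] $\cT_\gamma$ is monotone, commutes with adding constants, and is additive over functions of disjoint groups of coordinates. The derivative of $\cT_\gamma F$ in a parameter of $F$ is the $P_F$-mean of the derivative of $F$. Moreover,
\begin{equation}\label{eq:tangent}
\cT_\gamma F'\ge\cT_\gamma F+\E_{P_F}(F'-F)(x_k).
\end{equation}
\item[(ii)] For $\gamma,\gamma'\in\cG$, we have $\Gamma(0)/2\le w(\gamma,\A)\le1+\Gamma(0)/2$ and $|w(\gamma,\A)-w(\gamma',\A)|\le\frac32\|\gamma-\gamma'\|_{L^1}$. If $\F\subset\A$ is an $\epsilon$-net of $\A$, then $w(\gamma,\F)\ge w(\gamma,\A)-\epsilon\{1+\Gamma(0)\}$.
\item[(iii)] If $\eta(r)=\gamma(r/T)/\sqrt T$ on $[0,T)$, then $\cT_\eta(\sqrt n\,h_\A)=\sqrt{Tnd}\ w(\gamma\sqrt{n/d},\A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction in \eqref{eq:rec}, with Jensen's inequality at each step for \eqref{eq:tangent}. Part (iii) is a change of scale. For (ii) we use the formula of Bou\'e and Dupuis (1998) on each step of $\gamma$, as in Auffinger and Chen (2015). For an $L$-Lipschitz function $F$ and a Brownian motion $W$, it reads
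\begin{equation}\label{eq:control}
\cT_\gamma F=\sup_q\E\Big[F\Big(W_1+\int_0^1\gamma(t)q_t\,dt\Big)-\frac12\int_0^1\gamma(t)\|q_t\|^2dt\Big],
\end{equation}
where $q$ ranges over progressively measurable processes with $\|q_t\|\le L$. Take $F=\sqrt d\,h_\A$ and $L=\sqrt d$. The claims follow from $v^\T x\le h_\A(x)\le\|x\|$ for $v\in\A$, and from $h_\F(x)\ge h_\A(x)-\epsilon\|x\|$.
\end{proof}

Let $\zeta$ be a cascade law with atoms $0=t_0<\dots<t_k=T$. The Ruelle cascade with law $\zeta$ is a random probability vector $(\nu_\alpha)$ on the leaves $\alpha\in\mathbb N^k$ of a tree. The overlap of two leaves is $t_l$, where $l$ is the length of their common prefix. The cascade field $z(\alpha)$ is a centered Gaussian process, independent of the weights, whose coordinates are independent and have the overlap as covariance. When $T=1$, we identify the leaves with unit vectors in a Hilbert space. The next lemma is from Panchenko (2013, Section 2.3 and Theorem 4.4); see also Panchenko and Talagrand (2007).

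\begin{lemma}\label{lem:cascade}
Let $F$ be continuous and satisfy \eqref{eq:growth}.
\begin{enumerate}
\item[(i)] The variable $\log\sum_\alpha\nu_\alpha e^{F(z(\alpha))}$ has mean $\cT_\zeta F$, and its variance is bounded in terms of $\zeta$ only.
\item[(ii)] Sample $\alpha^1$ and $\alpha^2$ independently from the weights proportional to $\nu_\alpha e^{F(z(\alpha))}$, and average over all the randomness. Their overlap has distribution function $\zeta$. Given that it equals $t_l$, the pair $(z(\alpha^1),z(\alpha^2))$ has law $P_F^l$. Unconditionally, $z(\alpha^1)$ has the law of the endpoint of $P_F$.
\end{enumerate}
\end{lemma}

A sequence of random measures on unit vectors satisfies the \emph{Ghirlanda--Guerra identities asymptotically} if, for all $k\ge2$ and $p\ge1$ and every continuous function $f$ of $(R_{ll'})_{l,l'\le k}$,
\[
\E\langle fR_{1,k+1}^p\rangle-\frac1k\E\langle f\rangle\,\E\langle R_{12}^p\rangle-\frac1k\sum_{l=2}^k\E\langle fR_{1l}^p\rangle\to0 .
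\]
Let $\xi(v)=N^{3/8}\sum_{p\ge1}2^{-p}\theta_p\,\xi_p(v)$, where the $\xi_p$ are independent centered Gaussian processes with covariance $(v^\T v')^p$. Let $\E_\theta$ be the average over independent $\theta_p$, uniform on $[1,2]$.

\begin{lemma}\label{lem:GG}
\begin{enumerate}
\item[(i)] Consider countably many sequences of Gibbs measures proportional to $\exp\{H_N(v)+\xi(v)\}$, on finite sets of unit vectors, with $H_N$ independent of $\xi$. Suppose that in each sequence the log-partition function has variance $O(N)$, uniformly over $0\le\theta_p\le3$. If $a_N(\theta)$ is uniformly bounded, there are parameters $\theta_N$ with $a_N(\theta_N)\le\E_\theta a_N+o(1)$ along which every sequence satisfies the Ghirlanda--Guerra identities asymptotically.
\item[(ii)] Suppose that the identities hold asymptotically and the overlap array converges in law. Then the limiting law $\zeta$ of $R_{12}$ is supported in $[0,1]$. For any cascade laws $\zeta_j\to\zeta$ on $[0,1]$, the overlap arrays of the corresponding cascades converge to the same limit.
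\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem 3.2 of Panchenko (2013), the error in each identity has $\E_\theta$-mean tending to zero. That theorem is stated for the cube, but its proof uses only that all configurations have the same norm. Let $d_N(\theta)$ be a weighted sum of the absolute errors, over a countable dense family of test functions, such that $\E_\theta d_N\le\delta_N^2$ with $0<\delta_N\to0$. Any $\theta_N$ at which $a_N+d_N/\delta_N$ is at most its mean proves (i). Part (ii) combines Talagrand's positivity principle, Panchenko's ultrametricity theorem, and the resulting characterization of the array by the law of $R_{12}$; see Theorems 2.13--2.17 of the same book.
\end{proof}

The last lemma is a version of the usual continuity argument (Panchenko, 2013, Theorem 1.3) that allows quadratic growth.

\begin{lemma}\label{lem:sample}
Let $G$ be a random probability measure on a countable set of unit vectors, and let $G_K$ be the empirical measure of $K$ independent samples from $G$.
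\begin{enumerate}
\item[(i)] Let $F(v)$ be a process that is conditionally independent of the samples given $G$. Suppose that $\E\{e^{2F(v)}+F(v)^2\mid G\}\le C$ for all $v$. Then
\[
\E\Big|\log\int e^FdG-\log\int e^FdG_K\Big|\to0\quad\text{as }K\to\infty,
\]
at a rate depending only on $C$.
\item[(ii)] Let $g(v)$ be a centered Gaussian field of fixed dimension, independent of $G$ and the samples, whose coordinates are independent with covariance $v^\T v'$. Let $F$ be continuous and satisfy \eqref{eq:growth}, and let $\langle\cdot\rangle_F$ refer to the measure proportional to $e^{F(g(v))}G(dv)$. If $\psi$ is continuous with polynomial growth, then
\[
\E\big\langle\psi(R_{12},g(v^1),g(v^2))\big\rangle_F
\]
is bounded uniformly in $G$. It changes by $o(1)$ as $K\to\infty$, uniformly in $G$, when $G$ is replaced by $G_K$.
\end{enumerate}
Consequently, the quantity in (ii) and $\E\log\langle e^{F(g(v))}\rangle$ converge whenever the overlap array converges in law, to limits that depend only on the limiting array. The limits are unchanged if $F$ and $\psi$ are replaced by sequences that converge to them locally uniformly and obey the same bounds.
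\end{lemma}

\begin{proof}
(i) The two integrals differ by at most $\sqrt{C/K}$ in $L^2$. By Jensen's inequality, their logarithms are bounded below by the corresponding averages of $F$. So both logarithms are bounded in $L^2$. Their difference therefore tends to zero in probability, and then in $L^1$, uniformly.

(ii) By Jensen's inequality, $\langle e^F\rangle\ge\exp\{-C(1+\langle\|g\|^2\rangle)\}$. For a small $\delta>0$, we split according to whether $\langle\|g\|^2\rangle$ exceeds $\delta r^2$, and obtain
\[
\E\big\langle1\{\|g\|>r\}\big\rangle_F\le e^{-\delta r^2/4}\,\E e^{\|Z\|^2/4}+e^{C(1+\delta r^2)}\,\E\big[e^{C(1+\|Z\|)};\,\|Z\|>r\big]\le C'e^{-\delta'r^2}.
\]
This holds for every $G$, and hence also for $G_K$. It proves the uniform bound and reduces the rest to bounded $\psi$. For bounded $\psi$, the quantity is the mean of a bounded ratio. Its numerator and denominator are approximated in probability as in (i), and the denominator is bounded below in probability.

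For fixed $K$, the approximating quantities are expectations of continuous functions of $(R_{ll'})_{l,l'\le K}$. This gives the last two assertions.
\end{proof}

\section*{References}
\begingroup
\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Aizenman, M., Sims, R. and Starr, S.~L. (2003). Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} \textbf{68}, 214403.

Auffinger, A. and Chen, W.-K. (2015). The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} \textbf{335}, 1429--1444.

Auffinger, A. and Chen, W.-K. (2017). Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} \textbf{45}, 4617--4631.

Auffinger, A., Chen, W.-K. and Zeng, Q. (2020). The SK model is infinite step replica symmetry breaking at zero temperature. \emph{Comm. Pure Appl. Math.} \textbf{73}, 921--943.

Bah, B. and Tanner, J. (2010). Improved bounds on restricted isometry constants for Gaussian matrices. \emph{SIAM J. Matrix Anal. Appl.} \textbf{31}, 2882--2898.

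Bai, Z.~D. and Yin, Y.~Q. (1993). Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. \emph{Ann. Probab.} \textbf{21}, 1275--1294.

Blanchard, J.~D., Cartis, C. and Tanner, J. (2011). Compressed sensing: how sharp is the restricted isometry property? \emph{SIAM Rev.} \textbf{53}, 105--125.

Bou\'e, M. and Dupuis, P. (1998). A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} \textbf{26}, 1641--1659.

Cai, T.~T., Jiang, T. and Li, X. (2021). Asymptotic analysis for extreme eigenvalues of principal minors of random matrices. \emph{Ann. Appl. Probab.} \textbf{31}, 2953--2990.

Cand\`es, E.~J. and Tao, T. (2005). Decoding by linear programming. \emph{IEEE Trans. Inform. Theory} \textbf{51}, 4203--4215.

Chen, H.-B., Issa, V. and Mourrat, J.-C. (2025). Free energy of non-convex multi-species spin glasses with centered Ising spins. Preprint.

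Chen, H.-B. and Mourrat, J.-C. (2025). On the free energy of vector spin glasses with non-convex interactions. \emph{Probab. Math. Phys.} \textbf{6}, 1--80.

Crisanti, A. and Sommers, H.-J. (1992). The spherical $p$-spin interaction spin glass model: the statics. \emph{Z. Phys. B} \textbf{87}, 341--354.

Dong, Z., Jiang, T., Pham, T. and Yao, J. (2026). Extreme principal minors of Wishart and deformed GOE matrices. arXiv:2608.13154.

Feng, R., Tian, G., Wei, D. and Yao, D. (2022). Principal minors of Gaussian orthogonal ensemble. arXiv:2205.05732.

Franz, S. and Leone, M. (2003). Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} \textbf{111}, 535--564.

Gordon, Y. (1985). Some inequalities for Gaussian processes and applications. \emph{Israel J. Math.} \textbf{50}, 265--289.

Guerra, F. (2003). Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} \textbf{233}, 1--12.

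Han, F., Xu, S. and Zhou, W.-X. (2018). On Gaussian comparison inequality and its application to spectral analysis of large random matrices. \emph{Bernoulli} \textbf{24}, 1787--1833.

Hopfield, J.~J. (1982). Neural networks and physical systems with emergent collective computational abilities. \emph{Proc. Natl. Acad. Sci. USA} \textbf{79}, 2554--2558.

Jiang, T. and Qi, Y. (2024). Largest eigenvalues of principal minors of deformed Gaussian orthogonal ensembles and Wishart matrices. arXiv:2410.15160.

Li, G., Xu, X. and Gu, Y. (2019). Lower bound for RIP constants and concentration of sum of top order statistics. arXiv:1907.06054.

Mourrat, J.-C. (2021). Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} \textbf{2}, 281--339.

Panchenko, D. (2013). \emph{The Sherrington--Kirkpatrick Model}. Springer, New York.

Panchenko, D. (2014). The Parisi formula for mixed $p$-spin models. \emph{Ann. Probab.} \textbf{42}, 946--958.

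Panchenko, D. and Talagrand, M. (2007). Guerra's interpolation using Derrida--Ruelle cascades. arXiv:0708.3641.

Sakata, A. and Kabashima, Y. (2015). Replica symmetric bound for restricted isometry constant. In \emph{Proc. IEEE Int. Symp. Inform. Theory}.

Stojnic, M. (2013). Bounds on restricted isometry constants of random matrices. arXiv:1306.3779.

Stojnic, M. (2023). Studying Hopfield models via fully lifted random duality theory. Preprint.

Talagrand, M. (2011). \emph{Mean Field Models for Spin Glasses}, Vols. I and II. Springer, Berlin.

\endgroup
\end{document}
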